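\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\W}{\mathbf{W}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Green's Functions and Distances of Agmon Type]{Green's Functions of Nonlinear Elliptic Equations\\ and Intrinsic Distances of Agmon Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove matching upper and lower global bounds for Green's function of the equation
$$-\Delta_p u+\sigma\,u^{p-1}=\delta_y\quad\text{on}\ \ \R^n,\qquad 1<p<n,$$
where $\sigma\ge0$ is an arbitrary Borel measure that does not charge sets of zero $p$-capacity. Since $\sigma$ may be infinite, the Dirichlet problem in an arbitrary open set is included. The quotient of Green's function and the fundamental solution decays exponentially in the sum of three explicit terms: a potential of Wolff type at the point of observation, a potential of Riesz type at the pole, and a distance of Agmon type between the two. No doubling, Kato, or capacity density condition is imposed. To our knowledge, this is new even for $-\Delta+V$ with $V\ge 0$.

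The proof rests on a Hardy inequality with a capacitary weight, and it covers the operators $\dv\A(x,\nabla u)$ with measurable coefficients. For $p=2$ we give an application to sublinear equations in arbitrary domains.
\end{abstract}

\maketitle

\section{Introduction}

This paper is devoted to the equation
\begin{equation}\label{eq1}
-\Delta_p u+\sigma\,u^{p-1}=\delta_y\quad\text{in}\ \ \R^n,\qquad u\ge0,
\end{equation}
with $u$ vanishing at infinity. Here $1<p<n$, $\Delta_p$ is the $p$-Laplacian, and $\sigma$ belongs to the class $M_0$ of Borel measures with values in $[0,\infty]$ that vanish on sets of zero $p$-capacity. We do not assume that $\sigma$ is locally finite. If $\Om$ is open, and $\sigma=\infty_{\Om^c}$ is infinite on every subset of $\R^n\setminus\Om$ of positive capacity and zero in $\Om$, then \eqref{eq1} is the Dirichlet problem in $\Om$.

Our aim is to estimate the solution from both sides for every $\sigma\in M_0$. The solution is constructed by the usual approximation. Let $u_h$ be the finite energy solution of \eqref{eq1} with $\delta_y$ replaced by $f_h=\chi_{B(y,h)}/|B(y,h)|$. For $x\ne y$, we denote by $G(x,y)$ any limit point of $u_h(x)$ as $h\to0$. For $p=2$ this is the classical Green function. For $\sigma=0$ it is comparable to
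$$\Gamma(x,y)=|x-y|^{-\gamma},\qquad \gamma=\frac{n-p}{p-1}.$$

Our starting point is the work of Cao and Verbitsky \cite{CV}, who obtained matching pointwise bounds for $-\Delta_pu=\sigma u^q$ on $\R^n$, with $0<q<p-1$ and arbitrary $\sigma\ge0$. They found that the masses $\sigma(B)$ of balls must be supplemented by a set function defined through a localized inequality, and they built an intrinsic potential from it. The case of domains was left for later work. For $q=p-1$ and the same sign of the coefficient, bilateral estimates of fundamental solutions are due to Jaye and Verbitsky \cite{JV} and, for $p=2$, to Frazier, Nazarov and Verbitsky \cite{FNV}.

Less is known when the coefficient absorbs, as it does in \eqref{eq1}, or when a rough boundary is present. For $p=2$ there are general lower bounds \cite{GH, GV}, and general upper bounds obtained by Agmon's method \cite{Ag, ADFJM}, but they do not match. Shen \cite{Sh} proved two-sided bounds in terms of an Agmon distance for measures that satisfy a scale-invariant Kato condition and a doubling condition; see \cite{MP, Po} for extensions. These conditions make the critical radius of $\sigma$ a slowly varying function, and they exclude obstacles. For domains, a similar role is played by the capacity density condition \cite{An, Le}. We remove all such assumptions.

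\medskip

Our set function is the $\sigma$-capacity of Dal Maso and Mosco \cite{DM},
\begin{equation}\label{Theta}
\Theta(F)=\inf\Big\{\int_{\R^n}|\nabla\vp|^p\,dx+\int_F|1-\vp|^p\,d\sigma:\ \vp\in L^{1,p}_0(\R^n)\Big\}.
\end{equation}
It measures the mass of $\sigma$ that remains in $F$ after a set of small capacity is discarded, an idea that goes back to Molchanov (see \cite{MS}). For $\sigma=\infty_{\Om^c}$ it equals the $p$-capacity of $F\setminus\Om$. We put
$$\theta(z,r)=\frac{\Theta(B(z,r))}{r^{n-p}},$$
and form the potentials of Wolff and Riesz type
\begin{equation}\label{WI}
\mathcal W(x,R)=\int_0^R\theta(x,r)^{\frac1{p-1}}\,\frac{dr}r,\qquad
\mathcal I(y,R)=\int_0^R\theta(y,r)\,\frac{dr}r .
\end{equation}

These potentials do not detect whether $x$ can be reached from $y$. For that purpose we fix $\ep>0$ and introduce the critical radius
$$\rho(z)=\inf\{r>0:\ \theta(z,r)>\ep\}\in[0,\infty].$$
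The \emph{intrinsic distance} $d(x,y)$ is the least $N$ for which there are points $y=z_0,z_1,\dots,z_N=x$ with
\begin{equation}\label{path}
|z_i-z_{i-1}|\le\tfrac18\min\{\rho(z_{i-1}),\rho(z_i)\},\qquad i=1,\dots,N.
\end{equation}
If there are no such points, $d(x,y)=\infty$. This is a discrete version of the Agmon metric $ds/\rho$. Finally, let
\begin{equation}\label{D}
\D(x,y)=\mathcal W(x,|x-y|)+\mathcal I(y,|x-y|)+d(x,y).
\end{equation}

Our main result holds for every operator $\dv\A(x,\nabla u)$ that satisfies the conditions \eqref{structure} below, with ellipticity constant $\Lambda$, in place of $\Delta_p$.

\begin{theorem}\label{main}
Let $1<p<n$. There is $\ep_0=\ep_0(n,p,\Lambda)>0$ such that, for $0<\ep\le\ep_0$, every $\sigma\in M_0$, and all $x\ne y$,
\begin{equation}\label{two-sided}
C^{-1}\,\Gamma(x,y)\,e^{-C\,\D(x,y)}\le G(x,y)\le C\,\Gamma(x,y)\,e^{-\D(x,y)/C},
\end{equation}
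where $C$ depends only on $n$, $p$, $\Lambda$, and $\ep$. In particular, $G(x,y)>0$ if and only if $\D(x,y)<\infty$.
\end{theorem}

None of the three terms in \eqref{D} can be omitted (see Sec.~\ref{eg}). The two exponents in \eqref{WI} are the same as in the estimates of \cite{JV} for the opposite sign. The factor $e^{-c\mathcal W}$ in the upper bound is essentially the classical estimate of Maz'ya \cite{Maz70} and of Dal Maso and Mosco \cite{DM}. The other two factors, and the fact that the three together are sharp, are the content of the theorem.

Since $\D$ does not involve the operator, we obtain at once a comparison between different operators.

\begin{cor}\label{compare}
Let $G_1$ and $G_2$ be Green's functions of two operators satisfying \eqref{structure}, with the same $\sigma\in M_0$. Then $G_1/\Gamma\le C\,(G_2/\Gamma)^{1/C}$, where $C=C(n,p,\Lambda)$.
\end{cor}

The upper bound uses the following inequality. Let
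$$m(z)=\sup\{1/r:\ z\in B(\zeta,r),\ \theta(\zeta,r)>\ep\},$$
with $\sup\emptyset=0$. This function is lower semicontinuous, and $m\ge1/\rho$.

\begin{theorem}\label{hardy}
Let $1<p<n$, $\ep>0$, and $\sigma\in M_0$. Then, for all $w\in L_0^{1,p}(\R^n)$,
\begin{equation}\label{hardy-ineq}
\int_{\R^n}|w|^p\,m^p\,dx\le C(n,p,\ep)\Big(\int_{\R^n}|\nabla w|^p\,dx+\int_{\R^n}|w|^p\,d\sigma\Big).
\end{equation}
\end{theorem}

For uniformly fat complements this is the Hardy inequality of Ancona \cite{An} and Lewis \cite{Le}. For $p=2$ and arbitrary open sets it corresponds to a question of Maz'ya \cite{Maz18}. We understand that this case has recently been settled by semigroup methods, and we claim no priority for it.

\medskip

For $p=2$, Theorem~\ref{main} supplies the kernel needed to treat the equation of \cite{CV} in an arbitrary domain $\Om\subset\R^n$. Take $\sigma=\infty_{\Om^c}$ and $\ep=\ep_0$, and set
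$$\mathbf G_\tau\nu(x)=\int_\Om|x-y|^{2-n}\,e^{-\tau\D(x,y)}\,d\nu(y),$$
the kernel being infinite on the diagonal. For a Radon measure $\mu\ne0$ in $\Om$ and $0<q<1$, let $\kappa(\tau)$ be the least constant such that $\|\mathbf G_\tau\nu\|_{L^q(\mu)}\le\kappa(\tau)\,\nu(\Om)$ for all $\nu\ge0$.

\begin{cor}\label{sublinear}
Let $n\ge3$. There is $C=C(n)$ with the following properties.

{\rm (i)} The Green potential of every measure $\nu\ge0$ in $\Om$ lies between $C^{-1}\mathbf G_C\nu$ and $C\,\mathbf G_{1/C}\nu$.

{\rm (ii)} If $\kappa(1/C)<\infty$, then the problem $-\Delta u=\mu\,u^q$ in $\Om$, $u=0$ on $\partial\Om$, has a positive solution $u\in L^q(\mu)$. Conversely, if such a solution exists, then $\kappa(C)<\infty$.
\end{cor}

We point out two limitations. As in Gaussian bounds for heat kernels, the constants in the two exponents of \eqref{two-sided} are different, and so Corollary~\ref{sublinear}\,(ii) is a criterion only up to this constant. For $p\ne2$ we treat Green's function, but not arbitrary right-hand sides.

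The paper is arranged as follows. Sec.~\ref{pre} collects definitions and known facts. Sec.~\ref{local} contains local estimates and the proof of Theorem~\ref{hardy}. In Sec.~\ref{approx} we study the functions $u_h$, and in Sec.~\ref{proofs} we prove Theorem~\ref{main}. Examples are given in Sec.~\ref{eg}, and Corollary~\ref{sublinear} is proved in Sec.~\ref{sub}.

\section{Preliminaries}\label{pre}

Let $\A(x,\xi)$ be a Carath\'eodory function such that, for a.e.\ $x$, all $\xi\ne\xi'$, and all real $t\ne0$,
\begin{equation}\label{structure}
\begin{gathered}
\A(x,\xi)\cdot\xi\ge\Lambda^{-1}|\xi|^p,\qquad |\A(x,\xi)|\le\Lambda|\xi|^{p-1},\\
(\A(x,\xi)-\A(x,\xi'))\cdot(\xi-\xi')>0,\qquad \A(x,t\xi)=t|t|^{p-2}\A(x,\xi).
\end{gathered}
\end{equation}
We abbreviate $\A(x,\nabla u)$ to $\A(\nabla u)$. The letters $c$, $C$ denote positive constants depending only on $n$, $p$, $\Lambda$ and, wherever $\rho$ or $m$ is involved, on $\ep$. If $B$ is a ball, $tB$ is the concentric ball with $t$ times its radius. The symbol $dx$ is usually omitted from integrals.

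The space $L^{1,p}_0(\R^n)$ is the completion of $C_0^\infty(\R^n)$ in the norm $\|\nabla u\|_p$, and $\capa$ is the associated capacity. Sobolev functions are taken to be quasicontinuous. We write
$$E(w)=\int|\nabla w|^p+\int|w|^p\,d\sigma,\qquad X=L^{1,p}_0(\R^n)\cap L^p(\sigma).$$
All our statements are invariant under translations, and under dilations $z\mapsto rz$ accompanied by the change of $\sigma$ to $r^{p-n}\sigma(r\,\cdot)$.

In \eqref{Theta} one may assume $0\le\vp\le1$. The set function $\Theta$ is monotone and subadditive, and
\begin{equation}\label{Theta-cap}
\Theta(F)\le\capa(Z)+\sigma(F\setminus Z)\quad\text{for every open set}\ Z.
\end{equation}
Hence
\begin{equation}\label{theta-mono}
\theta\le C,\qquad \theta(z',r')\le(r/r')^{n-p}\,\theta(z,r)\quad\text{if}\ \ B(z',r')\subset B(z,r).
\end{equation}
In particular, the integrals \eqref{WI} are comparable to the corresponding sums over geometric sequences of radii, up to an additive constant.

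Let $U$ be a ball and let $f$ be bounded. A function $u\ge0$ in $W^{1,p}(U)\cap L^p(U,\sigma)$ \emph{solves $Lu=f$ in $U$} if
\begin{equation}\label{weak}
\int\A(\nabla u)\cdot\nabla\phi+\int u^{p-1}\phi\,d\sigma=\int f\phi
\end{equation}
for all $\phi\in W_0^{1,p}(U)\cap L^p(\sigma)$. For $U=\R^n$ we take $f$ with compact support and $u,\phi\in X$. For $f\ge0$ and nonnegative boundary values of finite energy, existence and uniqueness follow from the theory of monotone operators. The comparison principle follows by testing with $(u-v)_+$; see \cite{DMu}. The function $u_h\in X$ is defined by $Lu_h=f_h$.

Let $\phi\ge0$ be bounded. Testing \eqref{weak} with $\phi\min(u/t,1)$ and letting $t\to0$, we get
\begin{equation}\label{subsol}
\int\A(\nabla u)\cdot\nabla\phi+\int u^{p-1}\phi\,d\sigma\le\int f_+\phi,\qquad 0\le\phi\in W_0^{1,p}(U).
\end{equation}
Thus, for $f\ge0$, the \emph{absorbed measure} $\om=f+\dv\A(\nabla u)$ satisfies $\om\ge u^{p-1}\sigma$. If $U=\R^n$, we may also test with $(1-\phi)\min(u/t,1)$, where $\phi\in C_0^\infty$ and $0\le\phi\le1$. This gives $\int\phi\,d\om\le\int f$, and so
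\begin{equation}\label{mass}
\om(\R^n)\le\int f .
\end{equation}

Where $f=0$, the function $u$ is an $\A$-subsolution, and we use its upper semicontinuous representative, $u(z)=\operatorname{ess\,lim\,sup}_{\zeta\to z}u(\zeta)$. For a nonnegative $\A$-subsolution in $2B$ we have \cite{HKM}
\begin{equation}\label{cacc}
\int\eta^p|\nabla u|^p\le C\int u^p|\nabla\eta|^p,\qquad
\sup_Bu\le C\Big(\frac1{|B|}\int_{2B}u^p\Big)^{\frac1p},
\end{equation}
where $0\le\eta\in C_0^\infty(2B)$. We also use Trudinger's weak Harnack inequality \cite{Tr}. If $B$ has radius $r$, and $w>0$ is bounded and satisfies $-\dv\A(\nabla w)\ge-r^{-p}w^{p-1}$ in $8B$, then
\begin{equation}\label{WH}
\Big(\frac1{|B|}\int_{4B}w^s\Big)^{\frac1s}\le C(s)\inf_Bw,\qquad 0<s<\frac{n(p-1)}{n-p}.
\end{equation}

The Wolff potential of a measure $\nu\ge0$ is
$$\W\nu(z)=\int_0^\infty\Big(\frac{\nu(B(z,r))}{r^{n-p}}\Big)^{\frac1{p-1}}\frac{dr}r .$$
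It obeys the weak type estimate (see \cite{AH}, Sec.~6.3)
\begin{equation}\label{weaktype}
c\,|\{\W\nu>t\}|^{\frac{n-p}n}\le\capa(\{\W\nu>t\})\le C\,t^{1-p}\,\nu(\R^n).
\end{equation}

\begin{theorem}[\cite{KM}]\label{KM}
If $w\ge0$ is $\A$-superharmonic in $B(z,3r)$ and $\nu=-\dv\A(\nabla w)$, then
$w(z)\le C\inf_{B(z,r)}w+C\,\W\nu(z)$.
\end{theorem}

We record two consequences, both obtained by comparison with solutions for $\sigma=0$. First, let $v$ solve $Lv=f$ in $\R^n$, or in a ball with zero boundary values, where $0\le f\le Ca\,r^{-n}\chi_{B(z,r)}$. Then
\begin{equation}\label{decay}
v(\zeta)\le C\,a^{\frac1{p-1}}\max(r,|\zeta-z|)^{-\gamma}.
\end{equation}
Second, for $r\ge2h$, the supremum $M(r)$ of $u_h$ over $\{|z-y|\ge r\}$ is attained on the sphere $|z-y|=r$, and comparison with the capacitary potential of the ball gives
\begin{equation}\label{exterior}
M(R)\le C\,(r/R)^\gamma\,M(r),\qquad R\ge r.
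\end{equation}

\section{Local estimates and the Hardy inequality}\label{local}

The first lemma is a version of Maz'ya's boundary estimate. We follow the argument of Gariepy and Ziemer \cite{GZ}.

\begin{lemma}\label{growth}
Let $B=B(z,r)$. Suppose $Lu=f$ and $0\le u\le M$ in $8B$, where $f\le\lambda^{p-1}r^{-p}$ and $\lambda\ge0$. Then
$$\sup_Bu\le\big(1-c\,\theta(z,r)^{\frac1{p-1}}\big)M+\lambda .$$
\end{lemma}

\begin{proof}
We may assume $r=M=1$ and $\lambda>0$. Put $w=1-u+\lambda$ and $b=\inf_Bw\ge\lambda$. By \eqref{subsol}, $-\dv\A(\nabla w)\ge-w^{p-1}$. Test this inequality with $w^{-\alpha}\eta^p$, where $\alpha>0$ is small and $\eta$ is a cutoff function. Together with \eqref{WH}, this gives
$$\int_{2B}w^{-1-\alpha}|\nabla w|^p\le C\int_{4B}w^{p-1-\alpha}\le Cb^{p-1-\alpha}.$$
H\"older's inequality and \eqref{WH} with $s=(1+\alpha)(p-1)$ now yield $\int_{2B}|\nabla u|^{p-1}\le Cb^{p-1}$. Let $\eta\in C_0^\infty(2B)$ equal $1$ on $B$. Testing with $u\eta^p$, we obtain
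$$\int\eta^p|\nabla u|^p+\int\eta^pu^p\,d\sigma\le Cb^{p-1}.$$
Moreover, $\int_{2B}(1-u)^p\le\int_{2B}w^{p-1}\le Cb^{p-1}$. The choice $\vp=\eta(1-u)$ in \eqref{Theta} therefore shows that $\Theta(B)\le Cb^{p-1}$, which is the assertion.
\end{proof}

Apply the lemma with $\lambda=0$ to the balls $B(x,8^{-k}/2)$, $k\ge1$, and use \eqref{decay}. We obtain the following.

\begin{cor}\label{wiener}
If $|x-y|=1$ and $h<1/4$, then $u_h(x)\le Ce^{-c\,\mathcal W(x,1)}$.
\end{cor}

\begin{proof}[Proof of Theorem~\ref{hardy}]
We first show that, for $w\in X$ with $0\le w\le1$,
\begin{equation}\label{hardy-cap}
\int_{\{w=1\}}m^p\le C\,E(w).
\end{equation}
The idea is to let $w$ relax by a minimizing movement with geometrically increasing steps. Fix an integer $J$ and put $w_{J+1}=w$. For $k=J,J-1,\dots$, let $w_k\in X$ minimize
$$v\longmapsto E(v)+2^{kp}\|v-w_{k+1}\|_p^p .$$
By truncation, $0\le w_k\le1$. Put $a_k=2^k\|w_k-w_{k+1}\|_p$. Comparison with $v=w_{k+1}$ gives $E(w_k)+a_k^p\le E(w_{k+1})$, so that $\sum_ka_k^p\le E(w)$. Since $2^k\|w_k-w\|_p\le\sum_{j=k}^J2^{k-j}a_j$, Young's inequality for sequences yields
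\begin{equation}\label{square}
\sum_{k\le J}2^{kp}\|w_k-w\|_p^p\le2^pE(w).
\end{equation}

The Euler--Lagrange equation for $w_k$ reads $Lw_k=f$, for the $p$-Laplacian, with $|f|\le2^{kp}$. Let $K$ be large. The set $\{m>K2^k\}$ is a union of balls $B(\zeta,r)$ with $\theta(\zeta,r)>\ep$ and $2^kr<1/K$. On each of them, Lemma~\ref{growth} gives
$$w_k\le1-c\,\ep^{\frac1{p-1}}+K^{-\frac p{p-1}}.$$
Thus $w_k\le1-c'$ a.e.\ on that set, for suitable $K$ and $c'>0$ depending on $n,p,\ep$. By \eqref{square},
$$\sum_{k\le J}2^{kp}\,\big|\{w=1,\ m>K2^k\}\big|\le C\,E(w).$$
Letting $J\to\infty$ proves \eqref{hardy-cap}.

For general $w\in X$ we use Maz'ya's truncation method. Apply \eqref{hardy-cap} to $v_j=\min\{(2^{-j}|w|-1)_+,1\}$, $j\in\mathbb Z$. Since $\sum_j2^{jp}E(v_j)\le E(w)$, we get
$$\int|w|^pm^p\le\sum_j2^{(j+2)p}\int_{\{v_j=1\}}m^p\le C\,E(w).\qedhere$$
\end{proof}

The next two lemmas relate the absorbed measure to $\Theta$ and to the size of the solution.

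\begin{lemma}\label{absorbed}
Let $B$ be a ball of radius $r$. Suppose $Lv=f$ and $0\le v\le M$ in $2B$, where $0\le f\le M^{p-1}r^{-p}$. Then the absorbed measure satisfies $\om(B)\le CM^{p-1}\,\Theta(2B)$.
\end{lemma}

\begin{proof}
Assume $r=M=1$. Let $0\le\vp\le1$ be a competitor for $\Theta(2B)$ with finite energy in \eqref{Theta}, and let $\eta\in C_0^\infty(2B)$ equal $1$ on $B$. The function $\eta^p(1-\vp)^p$ is admissible in \eqref{weak}, so
$$\int\eta^p(1-\vp)^p\,d\om=\int\eta^p(1-\vp)^pv^{p-1}\,d\sigma\le\int_{2B}(1-\vp)^p\,d\sigma .$$
Put $\psi=\eta\vp$, and test $-\dv\A(\nabla v)=f-\om$ first with $v\psi^p$ and then with $\psi^p$. With Sobolev's inequality, this gives
$$\int\psi^p|\nabla v|^p+\int\psi^p\,d\om\le C\int(|\nabla\psi|^p+\psi^p)\le C\int|\nabla\vp|^p .$$
It remains to add the two estimates.
\end{proof}

The following is a variant of the known Wolff potential estimates for signed data. We derive it from Theorem~\ref{KM}.

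\begin{lemma}\label{lowerKM}
There is $\delta_0>0$ with the following property. Let $v\ge0$ be a bounded $\A$-subsolution in a ball $B$ of radius $r$, and let $\om=\dv\A(\nabla v)$. Suppose that, for some $t>0$,
$$|\{v<t\}\cap B|\le\delta_0|B|,\qquad\om(B)\le\delta_0\,t^{p-1}r^{n-p}.$$
Then $v\ge\frac34t-C\,\W(\om|_B)$ in $\frac14B$.
\end{lemma}

\begin{proof}
Assume $r=t=1$, and put $g=(1-v)_+$. Testing with $g\eta^p$, we find $\int_{\frac34B}|\nabla g|^p\le C\delta_0$. Let $w$ solve $-\dv\A(\nabla w)=\om$ in $\frac34B$ with $w-g\in W_0^{1,p}(\frac34B)$. Since $1-v$ solves the same equation, comparison gives $w\ge g$. Testing with $\min(w-g,1)$ and using Sobolev's inequality, we obtain $\|\min(w-g,1)\|_p^p\le C\delta_0$. As $g=0$ outside a set of measure $\delta_0|B|$, it follows that $\inf_{B(z,1/8)}w\le C\delta_0^{1/p}$ for $z\in\frac14B$. By Theorem~\ref{KM},
$$1-v(z)\le w(z)\le C\delta_0^{1/p}+C\,\W(\om|_B)(z).\qedhere$$
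\end{proof}

\section{Estimates of the approximate Green function}\label{approx}

Throughout this section $|x-y|=1$, $h$ is small, and $u=u_h$.

\subsection{Loss of flux near the pole.}

\begin{lemma}\label{flux}
We have $u(x)\le C\exp\big(-c\int_h^1\theta(y,r)\,\frac{dr}r\big)$.
\end{lemma}

\begin{proof}
Let $y=0$ and $B_r=B(0,r)$, and let $\om$ be the absorbed measure of $u$. For $r\ge2h$, with $M(r)$ as in \eqref{exterior}, put
$$H(r)=r^{n-p}M(r)^{p-1},\quad F(r)=1-\om(B_r),\quad \vartheta(r)=r^{p-n}\Theta(B_{8r}\setminus B_{4r}).$$
Then $H\le C$ by \eqref{decay}, and $F$ is nonincreasing and nonnegative by \eqref{mass}. If $\phi\in L_0^{1,p}(\R^n)$, $0\le\phi\le1$, and $\phi=1$ on $B_r$, then
\begin{equation}\label{flux-id}
\int\A(\nabla u)\cdot\nabla\phi=1-\int\phi\,d\om\le F(r).
\end{equation}
Use the identity in \eqref{flux-id} for a cutoff function between $B_{24r}$ and $B_{32r}$. Together with \eqref{cacc} and \eqref{exterior}, it gives
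\begin{equation}\label{flux-a}
F(64r)+H(64r)\le C_1H(16r).
\end{equation}

We claim that for each $K$ there is $C_K$ such that $H(r)\le KH(16r)$ implies
\begin{equation}\label{flux-b}
H(16r)\le C_KF(r),\qquad\vartheta(r)H(16r)\le C_K\,[F(r)-F(64r)].
\end{equation}
We may assume $H(16r)>0$. Normalize so that $r=1$ and $M(16)=1$, dividing $F$ and $\om$ by the same factor as $H$. Put $\mu=\om|_{B_{64}\setminus B_1}$. Its total mass is $\beta=F(1)-F(64)\le F(1)$. Both inequalities are trivial if $\beta\ge\beta_0(K)$, so we may suppose that $\beta$ is small.

Let $S=\{2<|z|<32\}$. We have $u\le C_K$ in $S$, and $u=1$ at some point with $|z|=16$. By \eqref{cacc}, $|\{u>c\}\cap S|\ge c_K$. Testing $\dv\A(\nabla u)=\om$ with $\eta^p(u+t)^{1-p}$ gives
$$\int_S|\nabla\log(u+t)|^p\le C(1+\beta t^{1-p}).$$
By Poincar\'e's inequality, for any small $\delta>0$ there is $t=t(K,\delta)>0$ such that $|\{u<t\}\cap S|\le\delta$ whenever $\beta\le\delta t^{p-1}$. We fix $\delta=\delta(n,p,\Lambda)$ small enough for the two arguments that follow, and take $\beta_0=\delta t^{p-1}$.

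By Lemma~\ref{lowerKM}, applied to unit balls, $u\ge t/2$ in $B_8\setminus B_4$ outside the open set $Z=\{\W\mu>ct\}$. By \eqref{weaktype}, $\capa(Z)\le C_K\beta$. Since $\om\ge u^{p-1}\sigma$, the rest of $B_8\setminus B_4$ has $\sigma$-measure at most $C_K\beta$. So \eqref{Theta-cap} gives the second inequality in \eqref{flux-b}.

For the first one, take $\phi=1-(1-\eta)^p(1-u/t)_+$ in \eqref{flux-id}, where $\eta$ is a cutoff function between $B_2$ and $B_4$. Young's inequality and Hardy's inequality in $\{|z|>4\}$ give
$$F(1)\ge\frac ct\int_{|z|>4}|\nabla\min(u,t)|^p-Ct^{p-1}|\{u<t\}\cap S|\ge(c'-C\delta)\,t^{p-1}.$$
This proves \eqref{flux-b}.

Now let $b=(2C_1C_{2C_1})^{-1}$ and $Y=\max(F,bH)$. If $H(r)>2C_1H(16r)$, then $H(64r)\le\frac12H(r)$ by \eqref{flux-a}. Otherwise \eqref{flux-a} and \eqref{flux-b} give $bH(64r)\le\frac12F(r)$. In both cases $bH(64r)\le\frac12Y(r)$. Next, if $H(r)>(2C_1/b)H(16r)$, then $F(64r)\le\frac12Y(r)$. Otherwise $F(r)-F(64r)\ge c\,\vartheta(r)F(64r)$. Since $\vartheta\le C$, we conclude that
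$$Y(64r)\le e^{-c\vartheta(r)}\,Y(r).$$
Iterate this from each of the radii $2h,4h,\dots,64h$, and take the best of the six results. It follows that $u(x)\le C\exp(-c\sum\vartheta(2^ih))$, the sum being over $i\ge1$ with $2^ih\le1/64$. By subadditivity of $\Theta$, and since $p<n$,
$$\int_h^1\theta(0,r)\,\frac{dr}r\le C+C\sum\vartheta(2^ih).\qedhere$$
\end{proof}

\subsection{Decay between spheres.}
Define a decreasing sequence of open sets by
$$\Om_j=\{|z-y|>2^{j-2}\}\quad(j\le0),\qquad\Om_j=B(x,2^{-j-1})\quad(j\ge1).$$
Put $r_j=2^{-|j|-2}$. Let $o_j=y$ for $j<0$, and $o_j=x$ for $j>0$. For $j\ne0$, the closure of $\Om_j\setminus\Om_{j+1}$ is the shell $S_j=\{r_j\le|z-o_j|\le2r_j\}$.

The \emph{cost} of a rectifiable curve is the integral of $\tilde m=m+(1+|z-y|)^{-1}$ with respect to arc length. For $i<j$, let $\Delta(i,j)$ be the infimum of the costs of curves from $\R^n\setminus\Om_i$ to $\overline\Om_j$. Clearly,
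\begin{equation}\label{superadd}
\Delta(i,k)\ge\Delta(i,j)+\Delta(j,k),\qquad i<j<k.
\end{equation}
For $r_j>4h$ or $j>0$, put $M_j=2^{\gamma\min(j,0)}\sup_{\Om_j}u$. By \eqref{decay} and \eqref{exterior},
\begin{equation}\label{Mj}
M_j\le C,\qquad M_k\le CM_j\quad(k\ge j),\qquad u(x)\le CM_j .
\end{equation}

\begin{lemma}\label{agmon}
For $i<j$ and all small $h$, we have $M_{j+1}\le C^{j-i}e^{-c\Delta(i,j)}M_{i-1}$.
\end{lemma}

\begin{proof}
We use Agmon's method. Let $m_l$ be bounded nonnegative continuous functions increasing to $m$. Define costs, and the numbers $\Delta_l$, with $m_l$ in place of $m$. Curves that start on $\partial\Om_i$ and have bounded cost have bounded length. Hence the Arzel\`a--Ascoli theorem and lower semicontinuity show that $\Delta_l\uparrow\Delta(i,j)$.

Let $\phi(z)$ be the minimum of $\Delta_l$ and the corresponding distance from $z$ to $\R^n\setminus\Om_i$. Then $\phi$ is bounded and Lipschitz, $|\nabla\phi|\le\tilde m$, $\phi=0$ off $\Om_i$, and $\phi=\Delta_l$ on $\Om_j$. Choose a cutoff function $\eta$ with $\eta=1$ on $\Om_i$, $\eta=0$ off $\Om_{i-1}$, and $\|\nabla\eta\|_p^p\le Cr_i^{n-p}$. Put $\psi=\eta e^{a\phi}$.

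By Theorem~\ref{hardy} and the classical Hardy inequality, $\int|w|^p\tilde m^p\le CE(w)$ for $w\in X$. In particular, $u\psi$ and $u\psi^p$ belong to $X$. Testing with $u\psi^p$, and noting that $\phi=0$ where $\nabla\eta\ne0$, we obtain
$$E(u\psi)\le C\int u^p|\nabla\psi|^p\le C\int u^p|\nabla\eta|^p+Ca^pE(u\psi).$$
For a fixed small $a$ the last term is absorbed. By Sobolev's inequality, with $p^*=np/(n-p)$,
$$\|u\|_{L^{p^*}(\Om_j)}\le Ce^{-a\Delta_l}\,r_i^{\frac{n-p}p}\sup_{\Om_{i-1}}u .$$
For $z\in\Om_{j+1}$ we have $B(z,r_j)\subset\Om_j$. Apply the second estimate in \eqref{cacc}, use $r_i\le2^{j-i}r_j$, and let $l\to\infty$.
\end{proof}

\begin{lemma}\label{convert}
If an arc of length $\ell$ has cost at most $1/8$, then $\rho\ge8\ell$ at both of its endpoints. Consequently, any two points $z,z'$ of a curve of cost $T$ satisfy $d(z,z')\le1+8T$.
\end{lemma}

\begin{proof}
Let $z$ be an endpoint, and suppose $\theta(z,r)>\ep$. Then $m\ge1/r$ on $B(z,r)$, so the cost is at least $\min(\ell,r)/r$. Hence $r\ge8\ell$. For the second statement, cut the curve into arcs of cost at most $1/8$.
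\end{proof}

\subsection{Propagation of positivity.}

\begin{lemma}\label{spread}
For every $\delta\in(0,1)$ there are $\ep_\delta,c_\delta>0$ with the following property. Let $B=B(z,r)$, $\theta(z,r)\le\ep_\delta$, and $|\{u\ge t\}\cap\frac12B|\ge\delta|B|$. Then $|\{u<c_\delta t\}\cap\frac12B|\le\delta|B|$.
\end{lemma}

\begin{proof}
Assume $r=t=1$. Choose $0\le\vp\le1$ with $\int|\nabla\vp|^p+\int_B(1-\vp)^pd\sigma\le2\ep_\delta$. Put $\psi=\eta(1-\vp)$, where $\eta$ is a cutoff function between $\frac12B$ and $B$. Let $s=e^{-T}$ with $T\geq 2$. Testing \eqref{weak} with $\psi^p(u+s)^{1-p}$ gives
$$\int\psi^p|\nabla\log(u+s)|^p\le C\int|\nabla\psi|^p+C\int\psi^p\,d\sigma\le C.$$
The function $g=(1-\vp)\log_+\frac1{u+s}$ vanishes where $u\ge1$, and $\|\nabla g\|_{L^p(\frac12B)}\le C+CT\ep_\delta^{1/p}$. At a point where $u<s$, either $\vp>\frac12$ or $g\ge T/4$. By the inequalities of Poincar\'e and Sobolev,
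$$|\{u<s\}\cap\tfrac12B|\le C(\delta)\big(T^{-1}+\ep_\delta^{1/p}\big).$$
Take $T$ large and $\ep_\delta$ small.
\end{proof}

Let $[u](z,r)$ be the largest $t$ such that $u\ge t$ on at least half of the ball $B(z,r/8)$. If $\ep_0$ is small, Lemma~\ref{spread} shows that
\begin{equation}\label{step}
[u](z',r')\ge c\,[u](z,r)\quad\text{if}\quad\theta(z,r)\le\ep_0,\quad|z-z'|\le\tfrac r4,\quad\tfrac r2\le r'\le2r .
\end{equation}
Between concentric balls one can do better than to iterate \eqref{step}.

\begin{lemma}\label{vertical}
Let $\ep_0$ be small enough. Suppose that $a\le b$ are integers and $\theta_k=\theta(z,2^k)\le\ep_0$ for $a\le k\le b$. Then
\begin{align}
[u](z,2^a)&\ge c\,\exp\Big(-C\sum_{k=a}^b\theta_k^{\frac1{p-1}}\Big)\,[u](z,2^b),\label{down}\\
[u](z,2^b)&\ge c\,2^{\gamma(a-b)}\exp\Big(-C\sum_{k=a}^b\theta_k\Big)\,[u](z,2^a).\label{up}
\end{align}
Moreover, if $\mathcal I(y,1)<\infty$ and $h$ is small, then
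\begin{equation}\label{start}
[u](y,2^b)\ge c\,2^{-\gamma b}\qquad\text{for}\quad2^{10}h\le2^b<2^{11}h .
\end{equation}
\end{lemma}

\begin{proof}
It is enough to prove \eqref{down} and \eqref{up} when the sum in question is at most a small constant $\delta_1$. Indeed, if $\ep_0$ is small in terms of $\delta_1$, then $[a,b]$ splits into consecutive blocks with sums at most $\delta_1$, all but one of them having sums at least $\delta_1/2$. Neighboring blocks are linked by \eqref{step}. By \eqref{step} we may also assume $b-a\ge7$. Put $B=B(z,2^a)$ and $B'=B(z,2^b)$.

\emph{Proof of \eqref{down}.} Let $2^b=1$, let $\delta>0$ be small, and let $\delta_1$ be small in terms of $\delta$. We may assume $[u](z,1)>0$. By Lemma~\ref{spread}, after dividing $u$ by $c_\delta[u](z,1)$ we have $|\{u<1\}\cap\frac12B'|\le\delta$. Choose $0\le\vp\le1$ with $\int|\nabla\vp|^p+\int_{B'}(1-\vp)^pd\sigma\le\delta$. Put $\psi=\eta(1-\vp)$, where $\eta$ is a cutoff function between $\frac14B'$ and $\frac12B'$. Testing with $\psi^p(1-u)_+$, we obtain
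$$\int_{\{u<1\}}\psi^p|\nabla u|^p\le C\int_{\{u<1\}}|\nabla\psi|^p+C\int\psi^p\,d\sigma\le C\delta .$$
Hence $g=\psi\min(u,1)$ satisfies
$$\int_{\frac14B'}\big(|\nabla g|^p+(1-g)^p\big)+\int_{\frac14B'}g^p\,d\sigma\le C\delta .$$
Let $v$ solve $Lv=0$ in $\frac14B'$ with boundary values $g$. By comparison, $0\le v\le\min(u,1)$. Testing with $v-g$ and using Poincar\'e's inequality, we get $\int_{\frac14B'}(1-v)^p\le C\delta$.

By Lemma~\ref{absorbed}, the absorbed measure of $v$ satisfies $\om(B(z,s))\le C\Theta(B(z,2s))$ for $s\le\frac18$. Thus Lemma~\ref{lowerKM} applies in $\frac18B'$ with $t=\frac12$. Splitting the Wolff potential at the radius $2^a/4$, we find that, in $\frac18B$,
$$v\ge\tfrac38-C\,\W(\om|_{\frac12B})-C\sum_{k=a}^b\theta_k^{\frac1{p-1}}.$$
Since $\om(\frac12B)\le C\theta_a2^{a(n-p)}$, estimate \eqref{weaktype} shows that $v\ge\frac14$ on at least half of $\frac18B$. The same is then true of $u$.

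\emph{Proof of \eqref{up} and \eqref{start}.} Let $S\subset\frac18B$, $|S|\ge2^{-n}|\frac18B|$, and $f=\lambda^{p-1}\chi_S/|S|$. Let $v$ solve $Lv=f$ in $\frac12B'$ with zero boundary values, and let $\om$ be its absorbed measure. By \eqref{decay},
\begin{equation}\label{v-bound}
v(\zeta)\le C_2\,\lambda\max(2^a,|\zeta-z|)^{-\gamma}.
\end{equation}
Apply Lemma~\ref{absorbed} to $\frac12B$, and to boundedly many balls of radius $2^{k-4}$ covering each annulus $\{2^{k-2}\le|\zeta-z|<2^{k-1}\}$, $a<k<b$. We get
$$\om(\tfrac14B')\le C\lambda^{p-1}\sum_{k=a}^b\theta_k\le\tfrac12\lambda^{p-1}.$$
Let $\eta$ be a cutoff function between $\frac18B'$ and $\frac14B'$. By \eqref{cacc},
$$\tfrac12\lambda^{p-1}\le\int\A(\nabla v)\cdot\nabla\eta\le C\,2^{b(n-p)}\Big(\frac1{|B'|}\int_{\frac12B'\setminus\frac1{16}B'}v^p\Big)^{\frac{p-1}p}.$$
Together with \eqref{v-bound}, this shows that $v\ge c\lambda2^{-\gamma b}$ on a subset of $\frac12B'$ of measure at least $c|B'|$. If $v\le u$, Lemma~\ref{spread} gives $[u](z,2^b)\ge c\lambda2^{-\gamma b}$.

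For \eqref{up}, take $t=[u](z,2^a)$ and $S=\{u\ge t\}\cap\frac18B$, and define $\lambda$ by $C_2\lambda2^{-\gamma a}=t$. Then $(v-u)_+$ vanishes a.e.\ on $S$. Testing both equations with this function shows that $v\le u$. For \eqref{start}, take $z=y$, $a=b-7$, and $f=f_h$. Then $v\le u$ by comparison, and the sum of the $\theta_k$ tends to zero with $h$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proofs}

By scaling we may assume $|x-y|=1$. We write $\mathcal W=\mathcal W(x,1)$ and $\mathcal I=\mathcal I(y,1)$.

\begin{proof}[Proof of the upper bound]
Let $g=\limsup_{h\to0}u_h(x)$. Then $g\le C$, and we may assume $g>0$. Put $Q=1+\log_+(1/g)$. We must show that $\D(x,y)\le CQ$. By Corollary~\ref{wiener} and Lemma~\ref{flux},
\begin{equation}\label{WI-bound}
\mathcal W+\mathcal I\le CQ .
\end{equation}

It remains to bound $d(x,y)$. The difficulty is that Lemma~\ref{agmon} loses a constant factor for each scale, so it cannot be used on long ranges of scales where $\sigma$ is negligible. Nor can such ranges simply be skipped: a cheap curve might cross them inside a thin tube that does not communicate with its surroundings. We select the ranges by an extremal argument.

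\emph{Step 1. Choice of scales.} By a \emph{family} we mean a finite collection of disjoint nonempty intervals $[i,j)$ of integers. Suppose that consecutive intervals are separated by at least two integers. Then Lemma~\ref{agmon} and \eqref{Mj} give $g\le C\prod C^{j-i}e^{-c\Delta(i,j)}$. Hence there is a constant $A\ge1$ such that, for every such family,
\begin{equation}\label{family}
\sum\,[\Delta(i,j)-A(j-i)]\le CQ .
\end{equation}
Put $A'=4A+2$ and $\ep'=(128A')^{p-n}\ep$. Let $T$ be the set of integers $j$ for which $|j|\le4$ or $\theta(o_j,64r_j)>\ep'$. By \eqref{theta-mono} and \eqref{WI-bound}, $\#T\le CQ$.

Consider the families that cover $T$ and in which every interval meets $T$. For such a family, set
$$\Phi=\sum\,[\Delta(i,j)-2A(j-i+5)].$$
By \eqref{superadd}, merging two consecutive intervals separated by at most four integers increases $\Phi$ by at least $2A$. So \eqref{family} shows that $\Phi$ is bounded above. Fix a family with $\Phi>\sup\Phi-1$. Its intervals are separated by at least five integers. Comparison with the family of the singletons of $T$ gives $\Phi\ge-12A\,\#T-1$. Combining this with \eqref{family}, we obtain
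\begin{equation}\label{sum-delta}
\sum\Delta(i,j)\le2\sum\,[\Delta(i,j)-A(j-i)]-\Phi\le CQ .
\end{equation}

\emph{Step 2. Anchors.} Let $[i,j)$ belong to our family. Replacing it by $[i-1,j+1)$ increases $\Phi$ by less than $1$. Hence there is a curve from $\R^n\setminus\Om_{i-1}$ to $\overline\Om_{j+1}$ of cost at most $\Delta(i,j)+A'$. It contains three consecutive nonoverlapping arcs. The first crosses the shell $S_{i-1}$ and lies in it, the second joins $\partial\Om_i$ to $\partial\Om_j$, and the third crosses the shell $S_j$ and lies in it. The second arc costs at least $\Delta(i,j)$, so each of the other two costs at most $A'$.

An arc that crosses $S_l$ has length at least $r_l$. If its cost is at most $A'$, it contains a subarc of length $r_l/\lceil8A'\rceil$ and cost at most $1/8$. By Lemma~\ref{convert}, it contains a point $z$ with
\begin{equation}\label{anchor}
z\in S_l,\qquad\rho(z)\ge r_l/(2A').
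\end{equation}
We call $z$ an \emph{anchor}. Each interval $[i,j)$ thus has two anchors, in $S_{i-1}$ and in $S_j$. By Lemma~\ref{convert}, their intrinsic distance is at most $8\Delta(i,j)+C$.

\emph{Step 3. Crossing the gaps.} A \emph{gap} is a maximal interval of integers not covered by the family. It does not meet $T$, so all its shells have the same center $o\in\{x,y\}$. Let $R$ be the largest of their radii $r_l$. Let $z\in S_l$ be an anchor, with $l$ in the gap. We claim that $\rho(z)\ge32R$.

By \eqref{anchor}, it suffices to consider radii $s$ with $r_l/(2A')\le s\le32R$. Let $r^*$ be the least radius of the gap with $r^*\ge\max(r_l,s/32)$. Then $B(z,s)\subset B(o,64r^*)$ and $r^*\le2A's$. By \eqref{theta-mono}, $\theta(z,s)\le(128A')^{n-p}\ep'=\ep$, which proves the claim.

The two anchors in a bounded gap are at Euclidean distance at most $4R$. They therefore form a single step in the sense of \eqref{path}. In each of the two unbounded gaps the same computation gives $\rho(o)\ge32R$, so the anchor is one step from $o$. The family has at most $\#T$ intervals. Adding up, and using \eqref{sum-delta}, we conclude that
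$$d(x,y)\le8\sum\Delta(i,j)+C\,\#T\le CQ .\qedhere$$
\end{proof}

\begin{proof}[Proof of the lower bound]
We may assume $\D(x,y)<\infty$. Let $y=z_0,\dots,z_N=x$ satisfy \eqref{path}, with $N=d(x,y)$. Put $\ell_i=|z_i-z_{i-1}|>0$, and define integers $k_i$ by $4\ell_i\le2^{k_i}<8\ell_i$. Put also $k_0=k_{N+1}=-\infty$ and $\ell_0=\ell_{N+1}=0$.

We define a walk on pairs $(z,k)$, where $k$ is called the level. At $z_i$ it passes from level $k_i$ to level $k_{i+1}$ by unit \emph{vertical} moves. If $i<N$, it then makes a \emph{horizontal} move to $(z_{i+1},k_{i+1})$. Every pair $(z,k)$ of the walk has $2^k<\rho(z)$, and so $\theta(z,2^k)\le\ep\le\ep_0$. Thus \eqref{step} applies to every move. The number of vertical moves is not controlled by $N$, however, and we have to shorten the walk.

\emph{Step 1. Counting excursions.} Let $k\le\max_ik_i$. An \emph{excursion below level $k$} is a maximal block of consecutive indices $i\in\{0,\dots,N+1\}$ with $k_i<k$. It is \emph{initial} if it contains $0$, \emph{final} if it contains $N+1$, and \emph{interior} otherwise. Each move from level $k$ to level $k-1$ begins an excursion below level $k$, and each move from $k-1$ to $k$ ends one. Call the excursion \emph{long} if the sum of its $\ell_i$ exceeds $2^k/16$, and \emph{short} otherwise. The number of long excursions, over all levels, is at most
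\begin{equation}\label{long}
\sum_{i=1}^N\sum_{k>k_i}16\,\ell_i\,2^{-k}=16\sum_{i=1}^N\ell_i\,2^{-k_i}\le4N .
\end{equation}

\emph{Step 2. Shortcuts.} Suppose that, for some level $K\ge3$, both the initial and the final excursion are short, and take the least such $K$. The first and the last visits to level $K$ take place at points at distance at most $1+2^K/8\le2^K/4$. We replace the part of the walk between these visits by one horizontal move. If there is no such level, we put $K=\max_ik_i$. In both cases the walk now stays at levels $k\le K$, and $K\le4N+3$ by \eqref{long}.

Any two interior excursions are nested or disjoint. We replace each maximal short interior excursion that remains by one horizontal move, at the level below which it takes place. Estimate \eqref{step} applies to these moves as well.

The new walk has at most $N+1$ horizontal moves, and at most $8N$ vertical moves that begin or end long excursions. All its other moves are of two kinds:
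\begin{itemize}
\item[(a)] the first arrival at a level $k\le K$, at a point $z$ with $|z-y|\le2^k/16$;
\item[(b)] the last departure from a level $k\le K$, at a point $z$ with $|z-x|\le2^k/16$.
\end{itemize}
Each level occurs at most once in (a) and at most once in (b). In case (a) we have $\theta(z,2^k)\le C\theta(y,2^{k+1})$, and in case (b) we have $\theta(z,2^k)\le C\theta(x,2^{k+1})$. These moves form at most $CN$ strings, each consisting of moves of one kind at a fixed point $z$.

\emph{Step 3. Conclusion.} Let $h$ be small. We start from \eqref{start} and follow the new walk, using \eqref{up} for the strings of kind (a), \eqref{down} for the strings of kind (b), and \eqref{step} for the other moves. If $b$ is the starting level, there are at most $K-b$ moves of kind (a). Also, by \eqref{theta-mono},
$$\sum_{k\le K}\Big(\theta(y,2^{k+1})+\theta(x,2^{k+1})^{\frac1{p-1}}\Big)\le C(\mathcal I+\mathcal W+N).$$
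Hence, for all sufficiently negative $a$,
$$[u_h](x,2^a)\ge c^N\,2^{-\gamma b}\,2^{-\gamma(K-b)}\,e^{-C(\mathcal I+\mathcal W+N)}\ge c\,e^{-C\,\D(x,y)} .$$
Since $u_h(x)\ge\limsup_{a\to-\infty}[u_h](x,2^a)$, the same bound holds for $u_h(x)$, uniformly in small $h$.
\end{proof}

Corollary~\ref{compare} follows by applying the upper bound to $G_1$ and the lower bound to $G_2$, with $\ep=\ep_0$.

\section{Examples}\label{eg}

In these examples $\ep$ is small and fixed.

\textbf{(1)} Let $d\sigma=dx$. Then $\theta(z,r)\approx\min(1,r^p)$, and $\rho$ is a positive constant. So $d(x,y)\approx1+|x-y|$, while $\mathcal W$ and $\mathcal I$ grow only logarithmically. Thus $d$ cannot be omitted from \eqref{D}.

\textbf{(2)} Let $d\sigma=\lambda|z|^{-p}dz$, with $\lambda>0$ small. By the classical Hardy inequality, $\Theta(B)\approx\sigma(B)$ for all balls $B$. Hence $\theta(z,r)\approx\lambda\min(1,r/|z|)^p$, $\rho\equiv\infty$, and $d(x,y)=1$. It follows that
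$$\D(x,y)\approx1+\lambda^{\frac1{p-1}}\log_+\frac{|x-y|}{|x|}+\lambda\,\log_+\frac{|x-y|}{|y|}.$$
So neither $\mathcal W$ nor $\mathcal I$ can be omitted, and for $p\ne2$ their exponents cannot be interchanged. This agrees with the radial solutions $|z|^\beta$ of the homogeneous equation, for which $\beta\approx\lambda^{1/(p-1)}$ or $-\beta-\gamma\approx\lambda$.

\textbf{(3)} Let $\sigma=\infty_{\Om^c}$, so that $\theta(z,r)=r^{p-n}\capa(B(z,r)\setminus\Om)$. Suppose that $\theta(z,r)>2^{n-p}\ep$ for all $z\in\partial\Om$ and $r>0$. Then $\rho$ is comparable to the distance to $\partial\Om$, and $\D$ is comparable to one plus the quasihyperbolic distance in $\Om$. For a general open set $\rho$ does not vary slowly, and it is essential that it be the \emph{first} scale at which the complement becomes visible. For instance, a small sphere is negligible in all large balls, and yet $G$ vanishes between its inside and its outside.

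\section{Sublinear equations in arbitrary domains}\label{sub}

Let $p=2$ and $\sigma=\infty_{\Om^c}$, and let $G_\Om$ be the Green function of the Laplacian in $\Om$. The problem in Corollary~\ref{sublinear} is understood as the integral equation $u=G_\Om(u^q\,d\mu)$. The kernel of $\mathbf G_\tau$ is a Borel function; for the term $d$, this follows from the upper semicontinuity of $\rho$.

\begin{proof}[Proof of Corollary~\ref{sublinear}]
The space $X$ consists of the functions in $L_0^{1,2}(\R^n)$ that vanish quasi-everywhere outside $\Om$. Hence $u_h=G_\Om f_h$ for $y\in\Om$ and small $h$. By the mean value property, $u_h(x)=G_\Om(x,y)$ for $x\in\Om\setminus\{y\}$ and small $h$. Integrating \eqref{two-sided} with respect to $\nu$ proves (i).

The kernel $G_\Om$ is positive, symmetric, and lower semicontinuous, and it satisfies the maximum principle. For such kernels, Quinn and Verbitsky \cite{QV} proved that $u=G_\Om(u^q\,d\mu)$ has a positive solution in $L^q(\mu)$ if and only if there is $\kappa<\infty$ with $\|G_\Om\nu\|_{L^q(\mu)}\le\kappa\,\nu(\Om)$ for all $\nu\ge0$. Combined with (i), this gives (ii).
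\end{proof}

\end{document}
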